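\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\osc}{osc}

\title[Scaling limit of the half space ASEP]{Convergence of the half space ASEP to the half space KPZ fixed point}
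\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the height function of the half space asymmetric simple exclusion process (ASEP) converges to the half space KPZ fixed point, for general initial data and jointly in space and time. This holds for every asymmetry, throughout the critical window of boundary densities and in the maximal current phase. Convergence of the basic coupling to the half space directed landscape follows. In the low density phase we prove Gaussian fluctuations of the current for all boundary rates. These results extend a theorem of He \cite{He} on the one point law of the boundary current from the empty configuration.

The proof compares the semigroups of the ASEP and the TASEP. Their difference is a pairing between a forward and a backward influence, and we bound these influences by negatively correlated quantities.
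\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Growth models in the Kardar--Parisi--Zhang (KPZ) class on a half line are expected to share a one parameter family of scaling limits, indexed by the strength of the boundary. At zero temperature this is now well understood. After the work on special initial data in \cite{BR,BBCS}, X.~Zhang \cite{Zh} solved the half space TASEP from general initial data and obtained the half space KPZ fixed point. Dauvergne and L.~Zhang \cite{DZ} then constructed the half space directed landscape as the limit of the TASEP and of exponential last passage percolation, and Chen \cite{Ch} proved convergence of polynuclear growth to the same objects.

Much less is known at positive temperature. For the half space ASEP, Barraquand, Borodin, Corwin, and Wheeler \cite{BBCW} found GOE fluctuations of the boundary current for one choice of rates. Following work of Imamura, Mucciconi, and Sasamoto \cite{IMS} on polymers and the KPZ equation, He \cite{He} established the Baik--Rains phase transition for this current. Both ASEP results concern a single time, the single position $0$, and the empty initial configuration.

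On the full line, Aggarwal, Corwin, and Hegde \cite{ACH1,ACH2} used line ensembles to prove convergence of the ASEP to the directed landscape and the KPZ fixed point. The half space problem is raised in \cite[Remark 1.5]{DZ}, and \cite[Section 1.3]{ACS} records that those methods have not been extended to it.

\subsection{Overview of results and proof}
We solve this problem by showing that the ASEP and the TASEP with the same boundary density have the same scaling limit.

Their generators differ by a reversible generator. By Duhamel's formula, the difference of the semigroups is therefore a sum over space and time of pairings $\langle\nabla_xF,\nabla_xG\rangle$. Here $\nabla_x$ measures the effect of flipping a corner of the height function $h$ at $x$, the function $G$ evolves by the TASEP, and $F$ evolves by the time reversed ASEP. The idea of comparing exclusion processes through such a formula and Dirichlet form estimates is due to Quastel and Sarkar \cite{QS}. We use none of their estimates.

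The Cauchy--Schwarz inequality only shows that the sum is bounded. Our main observation is that the two gradients are large on different configurations. A flip at $x$ affects $G$ only if $x$ maximizes $h$ plus an independent profile. We show that, up to a negligible error, it affects $F$ only if $x$ nearly maximizes $-h$ plus another independent profile. The Harris inequality decouples these events and gains a power of the scaling parameter. Close to the boundary, we use instead the exit exponent of a planar random walk from a cone.

This handles initial data resembling a random walk, with near critical boundary density. To pass to general data and to the maximal current phase, we prove an approximate variational formula, and we show that a change of boundary rates has essentially its largest effect on the current from the empty configuration. That current is controlled by \cite{He}.

\subsection{ASEP}
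The \emph{half space ASEP} has particles on $\{1,2,\dots\}$, at most one per site, which jump right at rate $1$ and left at rate $q\in[0,1)$. At site $1$, particles enter at rate $\alpha>0$ and exit at rate $\beta\ge0$. The \emph{effective density} $\rho\in(0,1]$ is the smallest root of
\[
\alpha(1-\rho)-\beta\rho=(1-q)\rho(1-\rho).
\]
Throughout, we speed up time by the factor $1/(1-q)$. Let $\eta_\tau$ be the configuration at (sped up) time $\tau$, and $N_\tau$ the net number of particles that have entered. The \emph{height function} is defined by
\[
h_\tau(0)=h_0(0)-2N_\tau,\qquad h_\tau(x)-h_\tau(x-1)=2\eta_\tau(x)-1,
\]
with $h_0(0)\in\Z$, and is interpolated linearly. For large real $n$ we set
\begin{equation}\label{eq:scale}
\fh^n_t(x)=n^{-1/2}h_{2n^{3/2}t}(2nx)+nt.
\end{equation}

\begin{assumption}\label{as}
The parameter $q$ is fixed, and one of the following holds.
\begin{itemize}
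\item[(i)] $\xi\in\R$, $\rho=\frac12+\frac{\xi}{2\sqrt n}$, and $\beta=\beta_n$ is bounded.
\item[(ii)] $\xi=\infty$, and $\alpha,\beta$ are fixed with $\rho>\frac12$.
\end{itemize}
\end{assumption}

Let $\cL_\xi(x,s;y,t)$, for $x,y\ge0$ and $s<t$, be the half space directed landscape whose parameter in the convention of \cite{DZ} is $-\xi$; see Theorem \ref{thm:DZ}. For functions $f_n,f:[0,\infty)\to[-\infty,\infty)$, with $f\not\equiv-\infty$ upper semicontinuous, we write $f_n\to f$ \emph{in UC} if the following three conditions hold. There is a $C$ with $f_n(x)\le C(1+x)$ for all $n,x$. Whenever $x_n\to x$, we have $\limsup f_n(x_n)\le f(x)$. For each $x$, there are $x_n\to x$ with $f_n(x_n)\to f(x)$.

\begin{theorem}\label{thm:main}
Under Assumption \ref{as}, take deterministic initial conditions with $\fh^n_0\to f$ in UC. Then
\[
\fh^n_t(y)\Longrightarrow\sup_{x\ge0}\big(f(x)+\cL_\xi(x,0;y,t)\big)
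\]
in law, for locally uniform convergence in $y\in[0,\infty)$, and jointly for any finite set of times $t>0$.
\end{theorem}

The limit is the half space KPZ fixed point started from $f$. In the remaining phase we have the following.

\begin{theorem}\label{thm:gauss}
Fix any $q,\alpha,\beta$ with $\rho<\frac12$, and start from the empty configuration. As $\tau\to\infty$, the variable $\tau^{-1/2}(N_\tau-\rho(1-\rho)\tau)$ converges in law to a centered Gaussian of variance $\rho(1-\rho)(1-2\rho)$.
\end{theorem}

\begin{remark}
For the empty configuration and $\tau=2n^{3/2}$, we have $\fh^n_1(0)=-(N_\tau-\tau/4)/(2^{-4/3}\tau^{1/3})$. Thus the GSE, GOE, and crossover statements of \cite[Theorem 1.1]{He} concern one marginal of Theorem \ref{thm:main}, for one initial condition and $\xi\ge0$. The Gaussian statement there assumes $\beta<\alpha$, which Theorem \ref{thm:gauss} removes. We do not treat the six vertex model, or positions at macroscopic distance from the boundary.
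\end{remark}

\subsection{The directed landscape}
Run all initial conditions with the same clocks. Let $W(x,r;y,\tau)$ be the height at $y$ at time $\tau$, started at time $r$ from the \emph{wedge} $-|\cdot-x|$. Interpolate linearly in $x$ and $y$, and set
\[
\cW^n(x,s;y,t)=n^{-1/2}W(2nx,2n^{3/2}s;2ny,2n^{3/2}t)+n(t-s).
\]
Our results and the characterization theorem of \cite{DZ} give the following.

\begin{corollary}\label{cor:DL}
Under Assumption \ref{as}, $\cW^n$ converges to $\cL_\xi$ in finite dimensional distributions.
\end{corollary}

\subsection{Outline}
Section \ref{sec:coupling} contains the estimates on the basic coupling, and Section \ref{sec:comp} the comparison with the TASEP. Section \ref{sec:prelim} states the limit theorems we quote and treats random walk initial data. Theorem \ref{thm:main} and Corollary \ref{cor:DL} are proved in Section \ref{sec:KPZ}, and Theorem \ref{thm:gauss} in Section \ref{sec:gauss}.

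\subsection{Notation}
We set $M=\lceil n^2\rceil$ and $K=\lceil\log^2n\rceil$. The product Bernoulli measure of density $\lambda$ is $\mu_\lambda$, and $\osc f=\max f-\min f$. The function $f|_I$ equals $f$ on $I$ and $-\infty$ elsewhere. Constants $C$ do not depend on $n$. An event has \emph{overwhelming probability} if its complement has probability $O(n^{-k})$ for every $k$, uniformly in the initial condition. Rounding a position changes a height by at most $1$, so we ignore rounding in rescaled statements.

\section{The basic coupling}\label{sec:coupling}
This section sets up the coupling, records two exact identities, and proves three estimates by following second class particles. Boundary rates are always bounded, and in asymptotic statements $\tau=O(n^{3/2})$.

\subsection{Graphical construction}
Put $\kappa=q/(1-q)$, $a=\alpha/(1-q)$, and $b=\beta/(1-q)$. If $\rho<1$, then
\begin{equation}\label{eq:a}
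a=\rho+b\rho/(1-\rho).
\end{equation}
Each $x\ge1$ has a \emph{down} clock of rate $1+\kappa$ and an \emph{up} clock of rate $\kappa$. At $x=0$ these rates are $a$ and $b$. A down or up ring at $x$ replaces $h(x)$ by
\[
\max_{|y-x|=1}h(y)-1\qquad\text{or}\qquad\min_{|y-x|=1}h(y)+1,
\]
respectively. We write $h^x$ for the result of an up ring. It equals $h+2\cdot1_x$ if $x$ is a local minimum, and $h$ otherwise. Let $\Phi_{r,\tau}$ be the resulting flow, and abbreviate $\Phi_\tau=\Phi_{0,\tau}$ and $W_\tau(x,y)=W(x,0;y,\tau)$.

The flow preserves the pointwise order of height functions and commutes with adding constants. Hence
\begin{equation}\label{eq:tri}
\Phi_{r,\tau}h(y)\ge h(x)+W(x,r;y,\tau).
\end{equation}
In particular, $W$ satisfies the reverse triangle inequality. The flow also preserves the order $\eta\le\eta'$ of configurations, which says that $h'-h$ is non-decreasing. Hence
\begin{equation}\label{eq:quad}
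W_\tau(x,y')-W_\tau(x,y)\le W_\tau(x',y')-W_\tau(x',y)\qquad(x\le x',\ y\le y').
\end{equation}
We call a system with the same $q$ and with rates $a'\ge a$, $b'\le b$ \emph{denser}. Its flow $\Phi'$ is obtained by adding down rings and deleting up rings at $0$. Then $\Phi'_\tau h\le\Phi_\tau h$, and $\eta\le\eta'$ persists when $\eta$ follows $\Phi$ and $\eta'$ follows $\Phi'$.

We also use the process on the \emph{segment} $\{0,\dots,M\}$, where $M$ has a down clock of some rate in $[0,1]$ and no up clock. With overwhelming probability there is no chain of successive rings at $M,M-1,\dots,\lceil M/2\rceil$ before time $\tau$. In that case the segment and half line evolutions agree on $[0,M/2]$ until time $\tau$, for all initial conditions. We refer to this as \emph{finite speed}.

\subsection{Two identities}
The first identity is a half space version of an exponential moment formula of Rains \cite{Ra}; see \cite{EJS}, and \cite{LS} for the ASEP on $\Z$. Taking $\lambda=\rho$ in it shows that $\mu_\rho$ is stationary.

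\begin{lemma}\label{lem:exp}
Let $\rho,\lambda\in(0,1)$, $z=\frac{\lambda(1-\rho)}{\rho(1-\lambda)}$, and $\eta_0\sim\mu_\lambda$. On the half line, and on the segment with rate $1-\lambda$ at $M$, every event $A$ satisfies
\[
\E[z^{N_\tau};\eta_\tau\in A]=e^{(\lambda-\rho)\tau}\mu_\lambda(A).
\]
\end{lemma}
\begin{proof}
On the segment, consider the forward equation with entries at site $1$ weighted by $z$ and exits there by $z^{-1}$. We compute the net flow into $\eta$ under $\mu_\lambda$, divided by $\mu_\lambda(\eta)$. The bulk contributes $\eta(M)-\eta(1)$ and the right end contributes $\lambda-\eta(M)$. By \eqref{eq:a}, the left end contributes
\[
\Big(a\frac{1-\rho}{\rho}-b\Big)\eta(1)+\Big(b\frac{\rho}{1-\rho}-a\Big)(1-\eta(1))=\eta(1)-\rho.
\]
The total is $\lambda-\rho$, which proves the identity. For the half line, take $A$ local and let $M\to\infty$, using that $|N_\tau|$ is at most the number of rings at $0$.
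\end{proof}

The second is a case of the color-position symmetry in type $B$ \cite{Bu}.

\begin{lemma}\label{lem:sym}
If $\beta=0$, the arrays $(W_\tau(x,y))_{x,y}$ and $(W_\tau(y,x))_{x,y}$ have the same law.
\end{lemma}
\begin{proof}
It suffices to treat the segment with rate $0$ at $M$. Let $\pi$ be a signed permutation of $\{\pm1,\dots,\pm M\}$, initially the identity. A down (up) ring at $j\ge1$ puts $\pi(j),\pi(j+1)$ in decreasing (increasing) order, and a ring at $0$ makes $\pi(1)$ negative. For $x\ge0$, the sites $j\ge1$ with $\pi(j)\le x$ form the ASEP started from the wedge at $x$, and
\[
W_\tau(x,y)=-\#\{j>y:\pi(j)\le x\}-\#\{j\le y:\pi(j)>x\},
\]
where $j$ takes both signs. Inverting $\pi$ exchanges $x$ and $y$ here. The law of $\pi$ is the coefficient vector of
\[
\exp\Big(\tau a(T_0-1)+\tau(1+\kappa)\sum_{j=1}^{M-1}(T_j-1)\Big)
\]
in the Hecke algebra of type $B$ with $T_0^2=T_0$ and $T_j^2=(1-q)T_j+q$. This element is fixed by the anti-automorphism $T_\pi\mapsto T_{\pi^{-1}}$.
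\end{proof}

\subsection{The label process}
We now view one configuration as an exclusion process on the discrepancies between two others, as in Bal\'azs and Sepp\"al\"ainen \cite{BS}, and apply G\"artner's transform \cite{Ga} to it. In the proofs we work on the segment and assume $q>0$. The explicit probability bounds extend to $q=0$ by continuity, and the half line statements follow by finite speed.

Take height functions $h^1,h,h^2$ with $\eta^1\le\eta\le\eta^2$; the superscripts $1,2$ are only indices. Let $h^1$ and $h$ follow $\Phi$, and let $h^2$ follow $\Phi$ or a denser flow. The \emph{label} $\ell_\tau=(h^2_\tau-h^1_\tau)/2$ has increments in $\{0,1\}$. Where it does not increase, the three configurations agree. Thus
\[
\zeta_\tau(\ell_\tau(y))=h_\tau(y)-\tfrac12\big(h^1_\tau(y)+h^2_\tau(y)\big)
\]
defines a path $\zeta_\tau$ with steps $\pm1$ on the range of $\ell_\tau$.

Call a ring at $0<y<M$ \emph{free} if $\ell(y+1)-\ell(y-1)=2$. A free ring changes neither $h^1$ nor $h^2$, and acts on $\zeta$ as a ring of the same type at the label $\ell(y)$. Any other bulk ring leaves $\zeta$ unchanged, since every label is attained away from $y$ both before and after it. A ring at an endpoint which is shared by all three functions can only delete an extreme label.

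Let $\cG$ be generated by the times and places of all rings, and the types of the rings which are not free. Then $h^1,h^2$ are $\cG$-measurable. Whether a ring is free does not depend on its own type or on the types of earlier free rings. So given $\cG$, the free rings are independently down with probability $1/(1+q)$ and up with probability $q/(1+q)$. Put
\[
u_\tau(j)=\E[q^{-\zeta_\tau(j)/2}\mid\cG],\qquad\theta=\frac{2\sqrt q}{1+q}<1.
\]
Checking separately the cases $\zeta(j-1)=\zeta(j+1)$ and $\zeta(j-1)\ne\zeta(j+1)$ shows that a free ring at label $j$ acts by
\begin{equation}\label{eq:heat}
u(j)\mapsto\tfrac\theta2\big(u(j-1)+u(j+1)\big).
\end{equation}
This map is linear, preserves order, and fixes both functions $q^{\pm j/2}$.

To \emph{split $h$ at $x$} means to take
\[
h^1_0=\max_{x'\le x}\big(h(x')-|\cdot-x'|\big),\qquad h^2_0=\max_{x'\ge x}\big(h(x')-|\cdot-x'|\big),
\]
both following $\Phi$. Then $h=\max(h_0^1,h_0^2)$ and $\zeta_0(j)=|j|$. Our first estimate says that \eqref{eq:tri} is nearly attained. For the full line, the limiting form of this statement is in \cite{ACH2}.

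\begin{lemma}\label{lem:var}
For any $h$, with overwhelming probability, all $y\le M/2$ satisfy
\[
0\le\Phi_\tau h(y)-\sup_x\big(h(x)+W_\tau(x,y)\big)\le K^2.
\]
\end{lemma}
\begin{proof}
Split $h$ at any point. By \eqref{eq:heat}, the bound $u(j)\le q^{j/2}+q^{-j/2}$ holds at all times, so $u_\tau(j)\le2q^{-|j|/2}$. Since $\zeta(\ell)-|\ell|=h-\max(h^1,h^2)$, Markov's inequality gives
\[
\PP\big(h_\tau(y)>\max(h^1_\tau(y),h^2_\tau(y))+K\big)\le2q^{K/2}.
\]
For an interval $I$, let $h_I=\max_{x\in I}(h(x)-|\cdot-x|)$. Splitting $h_{[i,k]}$ at $x\in[i,k]$ gives $h_{[i,x]}$ and $h_{[x,k]}$, and $h_{[i,i+1]}$ is a shifted wedge. Bisect $[0,M]$ repeatedly. There are at most $M$ splittings and $\lceil\log_2M\rceil\le K$ levels, so a union bound over splittings and $y$ finishes the proof.
\end{proof}

Next, a flip at $x$ is felt at $y$ only if $x$ is nearly optimal in this formula.

\begin{lemma}\label{lem:flip}
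On the segment, let $h$ have a local minimum at $0<x<M$. For all $y$ and $\tau$,
\[
\PP\big(\Phi_\tau h^x(y)\ne\Phi_\tau h(y),\ \ \Phi_\tau h(y)\ge h(x)+W_\tau(x,y)+K\big)\le\theta^{K/2}.
\]
\end{lemma}
\begin{proof}
Split $h$ at $x$. The configurations of $h^x$ and of $h(x)-|\cdot-x|$ also lie between $\eta^1$ and $\eta^2$. They define paths $\zeta^+$ and $\zeta^-$, with the same labels and free rings, starting from $|j|+2\cdot1_{j=0}$ and $-|j|$.

Let $j=\ell_\tau(y)$. Consider paths which start at label $j$ at time $\tau$, run backward in time, and step by $\pm1$ exactly when they meet a free ring at their current label. Let $\Gamma$ be the set of those ending at label $0$ at time $0$. Write $|\gamma|$ for the number of steps of $\gamma$, and let $J=\min_{\gamma\in\Gamma}|\gamma|\le\infty$, which is $\cG$-measurable. Choosing steps by fair coins shows $\sum_\Gamma2^{-|\gamma|}\le1$. By \eqref{eq:heat},
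\[
\E\big[q^{-\zeta^+_\tau(j)/2}-q^{-\zeta_\tau(j)/2}\mid\cG\big]=(q^{-1}-1)\sum_{\gamma\in\Gamma}(\theta/2)^{|\gamma|}\le(q^{-1}-1)\theta^J.
\]
We have $\zeta^+_\tau-\zeta_\tau\in\{0,2\}$, and $\zeta_\tau\ge0$ because $h_\tau\ge h_\tau^1,h_\tau^2$. Therefore $\PP(\zeta^+_\tau(j)\ne\zeta_\tau(j)\mid\cG)\le\theta^J$.

Along a path in $\Gamma$, the values of $\zeta$ and $\zeta^-$ change by $1$ at each step and are otherwise constant. Both end at $0$. Hence
\[
\Phi_\tau h(y)-h(x)-W_\tau(x,y)=\zeta_\tau(j)-\zeta^-_\tau(j)\le2J,
\]
and the event in the lemma forces $J\ge K/2$.
\end{proof}

Finally, we bound the effect of changing the boundary rates.

\begin{lemma}\label{lem:bdry}
Let $\Phi',W'$ belong to a denser system. For any $h$, with overwhelming probability,
\begin{equation}\label{eq:b1}
\Phi_\tau h(0)-W_\tau(0,0)\le\max_{r\le\tau}\big(\Phi'_rh(0)-W_r(0,0)\big)+3K.
\end{equation}
Moreover, with overwhelming probability, all $x,y\ge0$ satisfy
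\begin{equation}\label{eq:b2}
0\le W_\tau(x,y)-W'_\tau(x,y)\le W_\tau(0,0)-W'_\tau(0,0)+3K.
\end{equation}
\end{lemma}
\begin{proof}
We may assume $h(0)=0$. Take $h^1_r=W_r(0,\cdot)$, $h_r=\Phi_rh$, and $h^2_r=\Phi'_rh$, so that $\zeta_0(j)=j$. Define the $\cG$-measurable quantities
\[
R=K+\max_{r\le\tau}\ell_r(0),\qquad\Psi(j)=q^{-j/2}+q^{j/2-R}.
\]
Then $u_0\le\Psi$, and \eqref{eq:heat} fixes $\Psi$. A ring at $0$ does not change $\zeta$ at labels $\ge\ell(1)$. If afterwards there is a further label $j=\ell(0)=\ell(1)-1$, then $u(j)\le q^{-1/2}u(j+1)$, since $\zeta$ has steps $\pm1$. As $j\le R-K$,
\[
q^{-1/2}\Psi(j+1)=q^{j/2-R}(1+q^{R-j-1})\le(1+q^{K-1})\Psi(j).
\]
Thus $u_\tau\le(1+q^{K-1})^Q\Psi$, where $Q$ is the number of rings at $0$ in either system. At $j=\ell_\tau(0)$ we have $\Psi(j)\le2q^{j/2-R}$ and $\zeta_\tau(j)+j=h_\tau(0)-h^1_\tau(0)$. Markov's inequality gives
\[
\PP\big(h_\tau(0)-h^1_\tau(0)>2R+K\big)\le2q^{K/2}\,\E(1+q^{K-1})^Q.
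\]
Since $Q$ is Poisson with mean $O(n^{3/2})$, this proves \eqref{eq:b1}.

The function $\Phi'_rh-W'_r(0,\cdot)$ is non-decreasing in space, so its minimum is at $0$. This minimum is non-decreasing in $r$, because the flow preserves order. Hence for $r\le\tau$,
\[
\Phi'_rh(0)-W_r(0,0)\le\Phi'_rh(0)-W'_r(0,0)\le\Phi'_\tau h(0)-W'_\tau(0,0).
\]
Inserting this in \eqref{eq:b1}, with $h$ ranging over wedges, gives \eqref{eq:b2} for $y=0$ and all $x\le M$. A wedge at $x>M$ agrees on $[0,M]$ with a shift of the wedge at $M$, so finite speed covers these $x$ too. Finally, $W_\tau(x,y)-W'_\tau(x,y)$ is non-increasing in $y$, since the configurations are ordered.
\end{proof}

\section{Comparison with the TASEP}\label{sec:comp}
In this section we prove the central estimate. We work under Assumption \ref{as}(i), on the segment with rate $1-\rho$ at $M$. By the TASEP we mean the process with no up clocks, and with down clocks of rates $\rho,1,\dots,1,1-\rho$.

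On height functions with $h(0)\in2\Z$, let $m$ be the product of counting measure for $h(0)$ and $\mu_\rho$ for the configuration.

\begin{definition}
Fix $0=x_0<\dots<x_k$ and a non-zero, compactly supported, Lipschitz function $\varphi:\R^{k+1}\to[0,\infty)$. Let $z_i=\lfloor2nx_i\rfloor$. We call the probability measures with $m$-density
\[
F_0(h)=Z_n^{-1}\varphi\big(n^{-1/2}h(z_0),\dots,n^{-1/2}h(z_k)\big)
\]
\emph{admissible} initial data. The same definition applies on the half line.

A random height function $B$ on the segment, with $B(0)=0$ and law $\pi$, is \emph{$A$-regular} if
\begin{equation}\label{eq:reg}
\pi(B)\le\exp\big(An^{-1/2}\osc(B-B')\big)\pi(B')\qquad\text{for all }B,B'.
\end{equation}
\end{definition}

By the central limit theorem, $Z_n$ has order $n^{1/2}$. In particular $F_0\le Cn^{-1/2}$, and the law of the initial configuration is at most $C\mu_\rho$.

\begin{theorem}\label{thm:comp}
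Fix admissible initial data, $A,t>0$, and a compactly supported Lipschitz function $\chi$. Let $B$ be $A$-regular, let $c_n\in\R$, and put
\[
G_0(h)=\E\chi\big(n^{-1/2}\max(h+B)+c_n\big).
\]
For $\tau=2n^{3/2}t$, the values of $\E G_0(h_\tau)$ for the ASEP and the TASEP differ by $O(n^{-1/20})$.
\end{theorem}

\subsection{Maximizers and near maximizers}
Let $B_r$ be the TASEP started from $B$. For a fixed $h$ with configuration $\eta$, set
\[
p_{x,r}(\eta)=\PP(x\text{ maximizes }h+B_r).
\]
Let $\mathsf I$ be the set of integers in $[n^{1/8},M-n^{1/8}]$.

\begin{lemma}\label{lem:argmax}
For each $\epsilon>0$ there is a $C$ such that, for all $r\ge0$,
\[
\mu_\rho(p_{x,r})\le Cn^{-9/16+\epsilon}\quad(x\in\mathsf I),\qquad\mu_\rho(p_{x,r}^2)\le Cn^{-3/4+\epsilon}\quad(0\le x\le M).
\]
\end{lemma}
\begin{proof}
We first show that regularity persists in time. The weight $\mu_\rho(B)$ is proportional to $(\rho/(1-\rho))^{(B(M)-B(0))/2}$, so it satisfies \eqref{eq:reg} with a constant $A_0$. Let $\pi_r$ be the law of the configuration of $B_r$, and let $\psi_r=\pi_r/\mu_\rho$. The time reversal of the stationary TASEP has only up clocks, of rates $1-\rho,1,\dots,1,\rho$. If $\Phi^*$ is its flow, then $\psi_r(B)=\E\psi_0(\Phi^*_rB)$. This flow preserves order and commutes with constants, so it does not increase $\osc(B-B')$. Hence $\psi_r$ satisfies \eqref{eq:reg} with constant $A+A_0$, and $\pi_r$ does with $A'=A+2A_0$.

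Take a window of $w\le2n$ consecutive sites. Replacing the path $\omega$ in the window by $\omega'$ changes the height function by a function of oscillation at most $\osc\omega+\osc\omega'$. At least half of all $\omega'$ have $\osc\omega'\le C\sqrt n$. Summing \eqref{eq:reg} over these and over the configuration outside the window shows that $\omega$ has probability at most
\[
C2^{-w}\exp(A'n^{-1/2}\osc\omega).
\]
So each moment of its density with respect to simple random walk is bounded, uniformly in $n$, $r$, and the window. The same holds for $\mu_\rho$. By H\"older's inequality, it suffices to prove both bounds with $\epsilon=0$ for independent simple random walks, using only one window.

For the first bound, the sum of two walks must stay at or below its value at $x$ for $\lfloor n^{1/8}\rfloor$ steps on one side and $\lfloor n\rfloor$ steps on the other. This has probability at most $Cn^{-1/16}n^{-1/2}$.

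The quantity $\mu_\rho(p_{x,r}^2)$ is the probability that $x$ maximizes both $h+B_r$ and $h+B'_r$, where $B'_r$ is an independent copy. On one side of $x$, the planar walk $(h+B_r,h+B'_r)$ must then stay in a quadrant for $\lfloor n\rfloor$ steps. Its coordinates have correlation $\frac12$, so normalizing the covariance turns the quadrant into a cone of angle $2\pi/3$. A centered walk with bounded steps and identity covariance, started at a fixed point inside a convex cone of angle $\vartheta$, stays there for $n$ steps with probability $O(n^{-\pi/(2\vartheta)})$ \cite[Theorem 1]{DW}. After moving the corner of the quadrant by $(1,1)$, this gives $O(n^{-3/4})$.
\end{proof}

We call $x$ a \emph{near maximizer} of $X$ if $X(x)\ge\max X-K$.

\begin{lemma}\label{lem:near}
Let $h$ have configuration law $\mu_\lambda$ with $\lambda\in[\frac14,\frac34]$. For large $n$ and every function $V:\{0,\dots,M\}\to\R$, the expected number of near maximizers of $h+V$ in $\mathsf I$ is at most $CK^3$, with $C$ independent of $V$.
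\end{lemma}
\begin{proof}
Fix $x\in\mathsf I$, and consider the blocks of sites $(x-K^3,x]$ and $(x,x+K^3]$. Let $E$ be the event that both particle counts are within $K^2$ of $\lambda K^3$. Then $\PP(E^c)\le4e^{-2K}$. On $E$, fill $K$ uniformly chosen holes of the left block, and remove $K$ uniformly chosen particles from the right block.

Given their counts, the modified blocks are still uniform. Consecutive binomial probabilities in the relevant range have ratio $1+O(1/K)$. Hence the image of $\mu_\lambda(\,\cdot\cap E)$ is at most $C\mu_\lambda$.

The modification raises $h(x)$ by $2K$ and does not change $h$ at distance $K^3$ or more from $x$. If $x$ was a near maximizer, every maximizer is now within $K^3$ of $x$. Writing $x_*$ for the leftmost maximizer of $h+V$, we obtain
\[
\PP(x\text{ is a near maximizer})\le C\,\PP(|x_*-x|\le K^3)+4e^{-2K}.
\]
Now sum over $x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:comp}}
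\begin{proof}
Let $L$ and $L_0$ be the generators of the ASEP and TASEP height functions. They are bounded operators on $\ell^2(m)$. Both preserve $m$, since they preserve $\mu_\rho$ and commute with vertical shifts. By \eqref{eq:a}, $L-L_0$ has up and down rates $\kappa$ in the bulk, and up rate $b$ and down rate $b\rho/(1-\rho)$ at $0$. It is therefore reversible for $m$, and
\[
\langle F,(L-L_0)G\rangle=-\sum_{x=0}^{M-1}\kappa_x\langle\nabla_xF,\nabla_xG\rangle,\qquad\nabla_xF(h)=F(h^x)-F(h),
\]
where $\kappa_0=b$ and $\kappa_x=\kappa$ otherwise. Put $F_r=e^{rL^*}F_0$ and $G_r=e^{rL_0}G_0$. By Duhamel's formula, the difference to be estimated is
\begin{equation}\label{eq:duh}
\langle F_0,(e^{\tau L}-e^{\tau L_0})G_0\rangle=-\int_0^\tau\sum_x\kappa_x\langle\nabla_xF_r,\nabla_xG_{\tau-r}\rangle\,dr.
\end{equation}

\emph{Step 1: the gradient of $G$.} If a down ring at $x$ is applied to either one of $h$ and $B$, the maximum of their sum becomes $\max_{y\ne x}(h+B)(y)$. So we can move the rings from $h$ to $B$ one at a time, in reverse order. This gives
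\[
G_r(h)=\E\chi\big(n^{-1/2}\max(h+B_r)+c_n\big).
\]
All values of $h+B_r$ are even. Raising $h(x)$ by $2$ therefore changes the maximum only if $x$ was a maximizer. Since $\chi$ is Lipschitz with compact support,
\begin{equation}\label{eq:G}
|\nabla_xG_r(h)|\le Cn^{-1/2}p_{x,r}(\eta),\qquad\sum_{j\in\Z}|\nabla_xG_r(h+2j)|\le Cp_{x,r}(\eta).
\end{equation}

\emph{Step 2: the terms $x\notin\mathsf I$.} Since $\langle F,L_0F\rangle\le0$, differentiating $\|F_r\|^2$ gives
\[
2\int_0^\tau\sum_x\kappa_x\|\nabla_xF_r\|^2dr\le\|F_0\|^2\le Cn^{-1/2}.
\]
By \eqref{eq:G} and Lemma \ref{lem:argmax}, $\|\nabla_xG_r\|^2\le Cn^{-1/2}\mu_\rho(p_{x,r}^2)\le Cn^{-5/4+\epsilon}$. By Cauchy--Schwarz, the terms $x\notin\mathsf I$ of \eqref{eq:duh} contribute at most
\[
Cn^{-1/4}\big(n^{3/2}\,n^{1/8}\,n^{-5/4+\epsilon}\big)^{1/2}=Cn^{-1/16+\epsilon/2}.
\]

\emph{Step 3: the gradient of $F$.} In the bulk, $L^*$ has up rate $1+\kappa$ and down rate $\kappa$. So under $L^*$, the function $-h$ is an ASEP on the segment with the same $q$. Denote its flow by $\widehat\Phi$ and its wedge evolutions by $\widehat W$. Then $F_r(h)=\E F_0(-\widehat\Phi_r(-h))$. If $|h-h'|\le2$ everywhere, the definition of $F_0$ gives
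\[
\sum_j|F_0(h+2j)-F_0(h'+2j)|\le Cn^{-1/2}\sum_i1_{h(z_i)\ne h'(z_i)}.
\]
Let $h$ have a local minimum at $x\in\mathsf I$. Then so does $v=-h^x$, and $v^x=-h$. By Lemma \ref{lem:flip} and \eqref{eq:tri}, outside an event of probability $\theta^{K/2}$, the relation $\widehat\Phi_rv^x(z_i)\ne\widehat\Phi_rv(z_i)$ implies
\[
\max_y\big(-h(y)+\widehat W_r(y,z_i)\big)\le\widehat\Phi_rv(z_i)+2\le-h(x)+\widehat W_r(x,z_i)+K.
\]
Define, for every $\eta$,
\[
p^*_{x,r}(\eta)=\sum_i\PP\big(x\text{ is a near maximizer of }-h+\widehat W_r(\cdot,z_i)\big).
\]
Since $\nabla_xF_r$ vanishes unless $x$ is a local minimum, we have shown that for all $h$,
\begin{equation}\label{eq:F}
\sum_j|\nabla_xF_r(h+2j)|\le Cn^{-1/2}\big(p^*_{x,r}(\eta)+\theta^{K/2}\big).
\end{equation}

\emph{Step 4: the terms $x\in\mathsf I$.} Use as independent coordinates $\eta(j)$ for $j\le x$ and $1-\eta(j)$ for $j>x$. Every difference $h(x)-h(y)$ is increasing in these. Thus $p_{x,\tau-r}$ is increasing and $p^*_{x,r}$ is decreasing, and the Harris inequality gives
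\[
\mu_\rho(p^*_{x,r}\,p_{x,\tau-r})\le\mu_\rho(p^*_{x,r})\,\mu_\rho(p_{x,\tau-r}).
\]
Lemma \ref{lem:near}, applied to $-h$ conditionally on $\widehat W$, gives $\sum_{x\in\mathsf I}\mu_\rho(p^*_{x,r})\le CK^3$. Combine this with \eqref{eq:F}, the first bound in \eqref{eq:G}, and Lemma \ref{lem:argmax}. The terms $x\in\mathsf I$ of \eqref{eq:duh} contribute at most
\[
Cn^{3/2}\,n^{-1}\,(K^3+M\theta^{K/2})\,n^{-9/16+\epsilon}\le CK^3n^{-1/16+\epsilon}.
\]
Taking $\epsilon$ small completes the proof.
\end{proof}

\section{Asymptotics: Preliminaries}\label{sec:prelim}
Here we state the known limit theorems that we need, and deduce convergence from admissible data. From now on $\Rightarrow$ denotes convergence in law, locally uniformly in the case of functions.

\subsection{Known limits}
\begin{theorem}[{\cite[Theorems 1.3 and 1.6, Proposition 1.7]{DZ}}]\label{thm:DZ}
Under Assumption \ref{as} with $q=\beta=0$, we have $\cW^n\Rightarrow\cL_\xi$. The limit is continuous, and $\cL_\xi(x,s;y,t)=\max_z(\cL_\xi(x,s;z,s')+\cL_\xi(z,s';y,t))$ for $s<s'<t$. For each $t_0$ there is a finite random $\Xi$ such that all $u=(x,s;y,s+t)$ with $t\le t_0$ satisfy
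\begin{equation}\label{eq:shape}
|\cL_\xi(u)+(x-y)^2/t|\le\Xi\,t^{1/3}\log^2(2\|u\|_2/t).
\end{equation}
\end{theorem}
The landscape inherits stationary and independent time increments from $\cW^n$.

\begin{theorem}[{\cite[Theorem 1.1]{He}; see \cite{BBCS} for $q=0$}]\label{thm:He}
Under Assumption \ref{as} with $\beta=0$, the distribution function of $t^{-1/3}\cW^n(0,0;0,t)$ converges to $F_{GSE}$ if $\xi=\infty$, and to the Baik--Rains crossover distribution $F_{cross}(\cdot,\xi t^{1/3})$ if $0<\xi<\infty$.
\end{theorem}
About these laws we only use that $F_{cross}(\cdot,\xi)\to F_{GSE}$ as $\xi\to\infty$; see \cite{BR} and \cite[Definition 5.1]{He}.

We write
\[
T^n_tf(y)=\sup_{x\ge0}\big(f(x)+\cW^n(x,0;y,t)\big),
\]
and define $T_tf$ in the same way from $\cL_\xi$. These operators commute with taking maxima. If $f\not\equiv-\infty$ has a linear upper bound, then by \eqref{eq:shape} the supremum in $T_tf(y)$ can be restricted to a random compact set, locally uniformly in $y$. In particular $T_tf$ is continuous. By Lemma \ref{lem:var}, for initial data independent of the clocks,
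\begin{equation}\label{eq:var}
\fh^n_t-T^n_t\fh^n_0\to0\quad\text{locally uniformly, in probability.}
\end{equation}

\begin{lemma}\label{lem:TASEP}
Let $q=\beta=0$. If $f_n\to f$ in UC, then $T^n_tf_n\Rightarrow T_tf$. The same holds for random continuous $f_n\Rightarrow f$, independent of the clocks, with $\sup_xf_n(x)/(1+x)$ tight.
\end{lemma}
\begin{proof}
We claim that for all $C$ and $R$, the variable $\sup_{x\ge0,\,y\le R}(Cx+\cW^n(x,0;y,t))$ is tight. Given this, the points $x>\Lambda$ can be discarded with probability tending to $1$ as $\Lambda\to\infty$, uniformly in large $n$. The lemma then follows from Theorem \ref{thm:DZ} and Skorokhod's representation.

By monotonicity in $\alpha$, we may take $\xi$ finite. Since
\[
\cW^n(x,0;y,t)\le\cW^n(x,0;0,t+1)-\cW^n(y,t;0,t+1),
\]
we may take $y=0$. By Lemma \ref{lem:sym}, we may then bound $\sup_x(Cx+\cW^n(0,0;x,t))$ instead.

Choose $\xi'<\min(\xi,-C/2)$ and $\lambda=\frac12+\frac{\xi'}{2\sqrt n}$. Start from $\mu_\lambda$ with $h_0(0)=0$, so that $\fh^n_t\ge\cW^n(0,0;\cdot,t)$. In Lemma \ref{lem:exp} we have $\log z=4(\lambda-\rho)+O(n^{-3/2})$. Thus, with $\tau=2n^{3/2}t$,
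\[
\E[e^{c_n\fh^n_t(0)};\eta_\tau\in A]\le C'\mu_\lambda(A),\qquad c_n\to\xi-\xi'>0.
\]
Also $\fh^n_t(0)\ge\cW^n(0,0;0,t)$, which is tight. It follows that $\fh^n_t(0)$ is tight, and that events of small $\mu_\lambda$-probability have small probability for $\eta_\tau$, uniformly in $n$. Under $\mu_\lambda$, the rescaled height is a random walk with drift $2\xi'<-C$. Hence $\sup_x(Cx+\fh^n_t(x))$ is tight.
\end{proof}

\subsection{Admissible initial data}
Let $\xi$ be finite, and let $U^n=\fh^n_0$ be admissible. By Donsker's theorem $U^n\Rightarrow U$. Here $U$ is a Brownian motion of variance $2$ and drift $2\xi$, with $U(0)$ distributed by Lebesgue measure, reweighted by $\varphi(U(x_0),\dots,U(x_k))$. Random initial data are always independent of the clocks and of $\cL_\xi$.

\begin{proposition}\label{prop:adm}
Under Assumption \ref{as}(i), admissible data satisfy $T^n_tU^n\Rightarrow T_tU$.
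\end{proposition}
\begin{proof}
Let $X^n$ denote $\fh^n_t$ on the segment, for either the ASEP or the TASEP. By \eqref{eq:var} and finite speed, it suffices to prove $X^n\Rightarrow T_tU$. For the TASEP this follows from Lemma \ref{lem:TASEP}. In both models the law of the configuration remains at most $C\mu_\rho$, so $X^n-X^n(0)$ is tight in $C[0,R]$ for every $R$. It remains to show that $Y^n=\max_i(X^n(y_i)+c_i)$ has the same limit law in both models, for any finitely many $y_i\ge0$ and $c_i\in\R$, since these laws determine the joint distribution functions.

Fix $\gamma>0$, and let $v(y)=\max_i(c_i-\lambda|y-y_i|)$. The maximal inequality for a walk with negative drift applies under $\mu_\rho$, and hence under $C\mu_\rho$. So for $\lambda$ large and all large $n$, in both models,
\[
\PP\big(\max(X^n+v)>Y^n+\gamma\big)\le\gamma.
\]
Take $\Lambda>\max y_i$, and write $V(y)=v(0)+n^{-1/2}B(2ny)$. Give $B$ probability proportional to
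\[
\exp\Big(-A\sup_{[0,\Lambda]}|V-v|-A\big(V(M/2n)-V(\Lambda)\big)\Big).
\]
This law is $2A$-regular. On $[0,\Lambda]$, $V$ converges to a Brownian motion reweighted by $e^{-A\sup|V-v|}$. This concentrates near $v$ as $A\to\infty$, because Wiener measure has full support. Beyond $\Lambda$, $V$ is an independent random walk with drift tending to $-2A$. So for $A$ large and all large $n$, with probability at least $1-\gamma$ we have $V\le v+\gamma$ everywhere and $V\ge v-\gamma$ on $[0,\Lambda]$.

Consequently $|\max(X^n+V)-Y^n|\le2\gamma$ with probability at least $1-2\gamma$, in both models. Apply Theorem \ref{thm:comp} and let $\gamma\to0$. Then $\E\chi(Y^n)$ has the same limit in both models, for every compactly supported Lipschitz $\chi$. The TASEP limit is a probability law on $\R$, so this gives convergence in law.
\end{proof}

\subsection{Sandwiching}
As in \cite{ACH2}, we will use that ordered random variables with equal laws are equal. Thus if $Y_n\le Y'_n$ with probability tending to $1$, and both converge in law to the same limit, then $Y'_n-Y_n\to0$ in probability.

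Write $X_n\preceq X$ if for all $R,\gamma>0$ there are random functions $Y_n$, coupled with $X_n$, with the following two properties. They converge in law in $C[0,R]$ to a limit within Prokhorov distance $\gamma$ of $X$. Also $\liminf_n\PP(X_n\le Y_n\text{ on }[0,R])\ge1-\gamma$. Define $X_n\succeq X$ by reversing the inequality between $X_n$ and $Y_n$. By the previous paragraph and a diagonal argument, $X_n\preceq X$ and $X_n\succeq X$ together imply $X_n\Rightarrow X$.

\section{Asymptotics: The critical window and the maximal current phase}\label{sec:KPZ}
In this section we extend Proposition \ref{prop:adm} to all initial data, first for finite $\xi$ and then for $\xi=\infty$.

\subsection{The critical window}
We work under Assumption \ref{as}(i). A \emph{step profile} is a function which is constant on each of finitely many disjoint compact intervals of positive length, and is $-\infty$ elsewhere.

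\begin{lemma}\label{lem:step}
\textup{(a)} If $f_n\to f$ in UC and $f|_{[0,\Lambda]}\not\equiv-\infty$, then $T^n_t(f_n|_{[0,\Lambda]})\preceq T_t(f|_{[0,\Lambda]})$.

\textup{(b)} If $f$ is a step profile, then $T^n_tf\Rightarrow T_tf$.
\end{lemma}
\begin{proof}
Let $\phi$ be continuous on $[0,\Lambda+1]$ and let $k\ge2$. There are admissible data which, for large $n$, are within $1/k$ of $\phi$ on this interval with probability at least $1-1/k$. Indeed, take a fine grid $(x_i)$ ending at $\Lambda+1$ and $\varphi$ supported near $(\phi(x_i))_i$, and note that the limit consists of Brownian bridges between grid points. We say that such data \emph{approximate} $\phi$. Their increments beyond $\Lambda+1$ have law $\mu_\rho$, whatever $\phi$ and $k$ are. So by \eqref{eq:shape}, if $\phi_k(\Lambda+1)\to-\infty$ and $U^k$ is the limit of data approximating $\phi_k$, then the contribution of $x>\Lambda+1$ to $T_tU^k$ tends to $-\infty$, locally uniformly in probability.

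(a) Choose continuous $\phi_k$ decreasing to $f|_{[0,\Lambda]}$ on $[0,\Lambda+1]$, and let $U^{n,k}$ approximate $\phi_k+2/k$. For large $n$ we have $f_n\le\phi_k+1/k$ on $[0,\Lambda]$. Thus $T^n_t(f_n|_{[0,\Lambda]})\le T^n_tU^{n,k}$ with probability at least $1-1/k$. By Proposition \ref{prop:adm}, the right side converges to $T_tU^k$. By Dini's theorem, $T_tU^k\Rightarrow T_t(f|_{[0,\Lambda]})$ as $k\to\infty$.

(b) Let the intervals lie in $[0,\Lambda]$. By (a), only the lower bound is needed. For large $k$, choose continuous $\phi_k\le\max(f,-k)$ which equals $f$ on the intervals, except within $1/k$ of their endpoints. Let $U^{n,k}$ approximate $\phi_k$, and let $\widetilde U^{n,k}$ approximate the constant $1-k$, with the same increments beyond $\Lambda+1$. With probability at least $1-2/k$, we have $U^{n,k}\le\max(f+1/k,\widetilde U^{n,k})$ everywhere, and hence
\[
T^n_tU^{n,k}\le\max\big(T^n_tf+1/k,\ T^n_t\widetilde U^{n,k}\big).
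\]
Let $n\to\infty$ and then $k\to\infty$. By Proposition \ref{prop:adm}, the left side converges to $T_tf$ and the last term to $-\infty$. Thus $T^n_tf\succeq T_tf$.
\end{proof}

\begin{lemma}\label{lem:two}
Two systems with the same $q$ which satisfy Assumption \ref{as}(i), possibly with different $\xi$ and $\beta$, can be coupled so that $D^n_t=\sup_{x,y}|\cW^n-\widetilde\cW^n|(x,0;y,t)$ satisfies
\[
\lim_{R\to\infty}\limsup_n\PP(D^n_t>R)=0\quad(t>0),\qquad\lim_{t\to0}\limsup_n\PP(D^n_t>\gamma)=0\quad(\gamma>0).
\]
\end{lemma}
\begin{proof}
Couple both to one denser system, with $\beta'=0$ and a large fixed $\alpha'$. By \eqref{eq:b2}, each differs from the denser system by at most their difference at $(0,0;0,t)$, plus $o(1)$. At that point, Lemma \ref{lem:step}(a) bounds each of the two systems above by the corresponding $\cL_\xi(0,0;0,t)$, which tends to $0$ with $t$ by \eqref{eq:shape}. By Theorem \ref{thm:He}, the denser system converges there to $t^{1/3}$ times a GSE variable.
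\end{proof}

The next lemma shows that after a short time a wedge dominates a step profile.

\begin{lemma}\label{lem:short}
Let $x_n\to x$ and $\gamma>0$. For all sufficiently small $s>0$, and then all sufficiently small $\delta>0$,
\[
\limsup_n\PP\Big(\min_{z\in[x,x+\delta]}\cW^n(x_n,0;z,s)<-\gamma\Big)\le\gamma.
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:two}, we may assume $\beta=0$. Let $Y_n(z)=\max_{x'\in[x+1,x+2]}\cW^n(x',0;z,s)$. For $z\le z'$, apply \eqref{eq:quad} with the point $x'$ attaining $Y_n(z)$. This gives
\[
\cW^n(x_n,0;z',s)-\cW^n(x_n,0;z,s)\le Y_n(z')-Y_n(z).
\]
So the minimum in the lemma is at least
\[
\max_{z'\in[x+\delta,x+2\delta]}\cW^n(x_n,0;z',s)-\osc_{[x,x+2\delta]}Y_n.
\]
By Lemma \ref{lem:step}(b), $Y_n$ has a continuous limit, so the oscillation tends to $0$ in probability as $n\to\infty$ and then $\delta\to0$. By Lemmas \ref{lem:sym} and \ref{lem:step}(b), the first term converges in law to $\max_{z'\in[x+\delta,x+2\delta]}\cL_\xi(z',0;x,s)$. As $\delta\to0$ this tends to $\cL_\xi(x,0;x,s)$, which tends to $0$ with $s$ by \eqref{eq:shape}.
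\end{proof}

\begin{proposition}\label{prop:fin}
Under Assumption \ref{as}(i), if $f_n\to f$ in UC, then $T^n_tf_n\Rightarrow T_tf$.
\end{proposition}
\begin{proof}
We begin with the upper bound. Let $f_n(x)\le C(1+x)$, and put $g(x)=(C+1)x$. Take a second system with parameter $\widetilde\xi>(C+1)/2$, and admissible data $U^n$ for it. Since $U^n$ has drift $2\widetilde\xi$, the variable $\sup(g-U^n)$ is tight. By Proposition \ref{prop:adm} for the second system and Lemma \ref{lem:two}, $\sup_{[0,R]}T^n_tg$ is bounded above in probability. Now
\[
T^n_tf_n\le\max\big(T^n_t(f_n|_{[0,\Lambda]}),\ T^n_tg+C-\Lambda\big).
\]
Applying Lemma \ref{lem:step}(a) and taking $\Lambda$ large gives $T^n_tf_n\preceq T_tf$.

For the lower bound, fix $R$ and $\gamma$. Using a countable dense subset of the graph of $f$ and Dini's theorem, choose distinct $x_1,\dots,x_k$ with $f(x_i)>-\infty$ such that $\max_i(f(x_i)+\cL_\xi(x_i,0;\cdot,t))$ is within $\gamma$ of $T_tf$ on $[0,R]$, with probability at least $1-\gamma$. Choose $x_{i,n}\to x_i$ with $f_n(x_{i,n})\to f(x_i)$. Let $g_\delta$ be the step profile equal to $f(x_i)$ on $[x_i,x_i+\delta]$. Apply Lemma \ref{lem:short}, with $\gamma/k$, to each $x_{i,n}$. By the triangle inequality, for small $s$ and $\delta$ and large $n$,
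\[
T^n_tf_n\ge\sup_z\big(g_\delta(z)+\cW^n(z,s;\cdot,t)\big)-2\gamma
\]
with probability at least $1-2\gamma$. By Lemma \ref{lem:step}(b), the supremum converges in law to $\sup_z(g_\delta(z)+\cL_\xi(z,s;\cdot,t))$. As $s,\delta\to0$, this tends to $\max_i(f(x_i)+\cL_\xi(x_i,0;\cdot,t))$. Hence $T^n_tf_n\succeq T_tf$.
\end{proof}

\subsection{The maximal current phase}
\begin{proposition}\label{prop:inf}
Proposition \ref{prop:fin} also holds under Assumption \ref{as}(ii).
\end{proposition}
\begin{proof}
Let $\widetilde\cW^n$ belong to the system with the same $q,\beta$ and a finite parameter $\widetilde\xi>0$. Let $\cW'^n$ belong to the system with $\beta'=0$ and $\alpha'=\alpha$. For large $n$, the given system is denser than the first, and the second is denser than both. So $\cW'^n\le\cW^n\le\widetilde\cW^n$. By \eqref{eq:b2}, with overwhelming probability,
\[
0\le\widetilde T^n_tf_n-T^n_tf_n\le\widetilde\cW^n(0,0;0,t)-\cW'^n(0,0;0,t)+3Kn^{-1/2}.
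\]
The two variables on the right are ordered. After division by $t^{1/3}$, their limit laws are $F_{cross}(\cdot,\widetilde\xi t^{1/3})$ and $F_{GSE}$. This follows from Theorem \ref{thm:He}, since by Proposition \ref{prop:fin} the first limit does not depend on $\beta$. Hence the right side tends to $0$ in probability as $n\to\infty$ and then $\widetilde\xi\to\infty$.

By Proposition \ref{prop:fin}, $\widetilde T^n_tf_n\Rightarrow\widetilde T_tf$, whose law depends only on $\widetilde\xi$, $t$, and $f$. Apply the above first to the TASEP. Lemma \ref{lem:TASEP} then shows that $\widetilde T_tf\Rightarrow T_tf$ as $\widetilde\xi\to\infty$. Applying it to the given ASEP now yields $T^n_tf_n\Rightarrow T_tf$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:DL}}
\begin{proof}[Proof of Theorem \ref{thm:main}]
For one time, combine \eqref{eq:var} with Propositions \ref{prop:fin} and \ref{prop:inf}. Suppose that joint convergence holds for a finite set of times with maximum $s$, and let $t>s$. By \eqref{eq:tri},
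\[
Y^{n,\Lambda}:=\sup_{z\le\Lambda}\big(\fh^n_s(z)+\cW^n(z,s;\cdot,t)\big)\le\fh^n_t.
\]
The clocks after time $s$ are independent of the past. By Skorokhod's representation and the two propositions, $Y^{n,\Lambda}$ converges to $\sup_{z\le\Lambda}(T_sf(z)+\cL_\xi(z,s;\cdot,t))$, jointly with the earlier profiles. As $\Lambda\to\infty$, this increases to $T_tf$ by the composition law in Theorem \ref{thm:DZ}. Since also $\fh^n_t\Rightarrow T_tf$, the difference $\fh^n_t-Y^{n,\Lambda}$ tends to $0$ in probability, locally uniformly, as $n\to\infty$ and then $\Lambda\to\infty$. This completes the induction.
\end{proof}

For the corollary we use two more results of \cite{DZ}, described in Section 1.2 of that paper. First, the increments of $\cL_\xi$ in each coordinate satisfy two point tail bounds which imply Kolmogorov's continuity criterion on compact sets. Second, a continuous random function $\cM$ on the same domain has the law of $\cL_\xi$ if it has the following three properties.
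\begin{itemize}
\item[(1)] $\cM(x,s;y,t)\ge\cM(x,s;z,s')+\cM(z,s';y,t)$ for $s<s'<t$.
\item[(2)] The functions $\cM(\cdot,s_i;\cdot,t_i)$ are independent for disjoint intervals $(s_i,t_i)$.
\item[(3)] It has KPZ fixed point marginals: for all $s<t$ and finitely many $x_i,c_i$, the process $\max_i(c_i+\cM(x_i,s;\cdot,t))$ has the same law as for $\cL_\xi$.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{cor:DL}]
Restrict all coordinates to a countable set containing the rationals and the points of interest, and let $\cM$ be a subsequential limit of $\cW^n$ there. It inherits (1) and (2), and Propositions \ref{prop:fin} and \ref{prop:inf} give (3).

We claim that two values of $\cM$ whose arguments differ in one coordinate have the same joint law as for $\cL_\xi$. For $y$ and $t$, this is Theorem \ref{thm:main}. For $x$, property (3) determines the law of $\cM(\cdot,s;y,t)$. For $s$, take the supremum over $z$ in (1). The two processes in $z$ are independent and have the same laws as for $\cL_\xi$. So both sides have the same law and are equal, which identifies the joint law of $\cM(x,s;y,t)$ and $\cM(x,s';y,t)$.

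Thus $\cM$ has a continuous extension, which still satisfies (1)--(3), and so has the law of $\cL_\xi$.
\end{proof}

\section{Asymptotics: The low density phase}\label{sec:gauss}
In this section the rates are fixed, with $\rho<\frac12$. Let $N_\tau$ be the current from the empty configuration and $N^\lambda_\tau$ the current from $\mu_\lambda$, with the initial configurations coupled monotonically. Then $N^\lambda_\tau$ is non-increasing in $\lambda$. We show that the initial density hardly matters, and then apply Lemma \ref{lem:exp}.

\begin{lemma}\label{lem:forget}
For $\lambda\in(\rho,\frac12)$, we have $\tau^{-1/2}(N_\tau-N^\lambda_\tau)\to0$ in probability.
\end{lemma}
\begin{proof}
We have $W_r(0,0)=-2N_r$. By \eqref{eq:tri} and Kingman's theorem, $N_r/r$ converges almost surely to $j=\lim\E N_r/r$. Here and below integer times suffice, as there are $o(r)$ rings at $0$ during $[r,r+1]$. By monotonicity, the law of $\eta_r$ increases to a stationary law which is stochastically below $\mu_\rho$, and which has mean current $j$ across every bond. A limit point of the averages of its translates is translation invariant and stationary for the ASEP on $\Z$. By Liggett's theorem \cite{Li}, every such law is a mixture of product Bernoulli measures. The densities in this mixture are at most $\rho$, so $j\le\rho(1-\rho)$.

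Let $N'_r$ be the current from $\mu_\lambda$ in the denser system with the same $\beta$ and effective density $\frac12$. Lemma \ref{lem:exp}, with $z=\lambda/(1-\lambda)<1$, gives
\[
\PP\big(N'_r\le\lambda(1-\lambda)r\big)\le\exp\Big(r\int_\lambda^{1/2}\Big(\frac{\lambda(1-\lambda)}{v(1-v)}-1\Big)dv\Big),
\]
which decays exponentially. So $\liminf N'_r/r\ge\lambda(1-\lambda)>j$, and $\sup_r(N_r-N'_r)<\infty$ almost surely. By \eqref{eq:b1} with $n=\tau^{2/3}$, with overwhelming probability,
\[
0\le N_\tau-N^\lambda_\tau\le\sup_r(N_r-N'_r)+\tfrac32K.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
For $u\in\R$, define $\lambda_u$ by $\frac{\lambda_u}{1-\lambda_u}=e^{u/\sqrt\tau}\frac\rho{1-\rho}$. With $\sigma^2=\rho(1-\rho)(1-2\rho)$, we have
\[
\lambda_u-\rho=\rho(1-\rho)u\tau^{-1/2}+\tfrac12\sigma^2u^2\tau^{-1}+O(\tau^{-3/2}).
\]
Let $X_\tau=\tau^{-1/2}(N_\tau-\rho(1-\rho)\tau)$, and define $X_\tau(u)$ in the same way from $N^{\lambda_u}_\tau$. Lemma \ref{lem:forget} and monotonicity give $X_\tau-X_\tau(u)\to0$ in probability. Lemma \ref{lem:exp} gives
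\begin{equation}\label{eq:mgf}
\E e^{uX_\tau(u)}\to e^{\sigma^2u^2/2}.
\end{equation}
Taking $u=\pm1$ shows that $X_\tau$ is tight.

It remains to check uniform integrability. Following rings backward in time shows that $h_\tau(0)$ depends only on the initial heights in $[0,R]$, where $R$ is determined by the clocks and is dominated by a Poisson variable of mean $C\tau$. Hence $|N^{\lambda_u}_\tau-N^{\lambda_{4u}}_\tau|$ is at most the number of initial discrepancies in $[1,R]$. Each site is independently a discrepancy with probability $O(\tau^{-1/2})$, so
\[
\E e^{4|u||X_\tau(u)-X_\tau(4u)|}\le\E(1+C/\tau)^R\le C'.
\]
By Cauchy--Schwarz and \eqref{eq:mgf} at $4u$, the expectation $\E e^{2uX_\tau(u)}$ is bounded. Therefore every subsequential limit of $X_\tau$ has moment generating function $e^{\sigma^2u^2/2}$, which proves the theorem.
\end{proof}

\end{document}
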